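\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\title{CKP Hierarchy, Theta Functions\\ and the Schottky Problem for Ramified Prym Varieties}
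\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the analogue of Novikov's conjecture for the CKP hierarchy. An abelian variety with a polarization of type $(1,\dots,1,2,\dots,2)$ is the Prym variety of a ramified double covering of smooth curves if and only if it carries a nondegenerate theta function which solves the CKP equation. One quadratic identity on the zero divisor of the theta function already suffices. The number of branch points is arbitrary, and the abelian variety is not assumed to be simple or general.
\end{abstract}

\noindent{\it 2020 Mathematics Subject Classification:} 14H40; 14H42; 14H70; 37K10

\section{Introduction}

This paper continues the study of the CKP hierarchy begun by Date, Jimbo, Kashiwara and Miwa \cite{DJKM}. The tau function of this hierarchy was constructed from free bosons by van de Leur, Orlov and Shiota \cite{LOS}, and from the Lax operator in \cite{CW,KZ}. Its quasi-periodic solutions live on Prym varieties of double coverings with any positive number of branch points \cite{DJKM,KZ,Mir}. We shall show that, conversely, the CKP equation characterizes these Prym varieties (Theorem~\ref{main}). The corresponding statement for the KP equation and Jacobians is Novikov's conjecture, proved by Shiota \cite{Sh}. Principally polarized Prym varieties were studied by soliton equations in \cite{Sh2,Tai}, and characterized by Krichever \cite{KrP} for two branch points and by Grushevsky and Krichever \cite{GK} for unramified coverings. With more branch points and a base of positive genus the polarization is no longer a multiple of a principal one. For this case Krichever \cite{KrI} characterized the Jacobian of the covering curve together with the Prym variety inside it. Recently Sheinman \cite{She} conjectured a characterization of an isogenous principally polarized variety by a Schr\"odinger equation and proved its necessity. Our criterion involves only the given polarized variety, and it describes the Prym locus exactly, with no additional components and no singular curves.

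The theorem is stated in Section~\ref{S2}, where we also prove its direct part. In Section~\ref{S3} we start from the identity (\ref{div}) on the divisor of a theta function and construct a formal wave function and a spectral curve with an involution. Here we adapt the method of Krichever \cite{KrF} and of Krichever and Shiota \cite{KS}; the idea of working on the divisor is also found in \cite{AD}. For non-principal polarizations this method alone does not identify the abelian variety. The examples of \cite{KS} show that the spectral curve may be singular and that a whole factor of the variety may be unrelated to it. In Section~\ref{S4} we use the CKP bilinear identity to extend the wave function over the whole variety, and we measure both defects by a Lagrangian subsheaf of a symplectic vector bundle, see (\ref{class}). In Section~\ref{S5} we prove that this bundle is zero for polarizations of type $(1,\dots,1,2,\dots,2)$. The first step there is an application of Torelli's theorem in the manner of Welters \cite{Wel}. At the end we give some examples.

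\section{Prym varieties and the CKP equation}\label{S2}

In this section we state the result and prove that Prym varieties give solutions. We work over~$\CC$. The dual of an abelian variety $X$ is $\hat X=\Pic^0(X)$. We identify a N\'eron--Severi class $\ell$ with its Hermitian form, write $\ell\ge0$ if this form is positive semidefinite, and denote by $\phi_\ell\colon X\to\hat X$ the associated homomorphism.

\subsection{Prym varieties}\label{S21}

Let $C$ be a smooth connected projective curve of genus $g$ with an involution $\sigma$ which has $r>0$ fixed points. Let $\pi\colon C\to C_0=C/\sigma$, and let $h$ be the genus of $C_0$. The covering is defined by a line bundle $\delta$ of degree $r/2$ on $C_0$, and $K_C=\pi^*(K_{C_0}\otimes\delta)$. Let $J$ be the Jacobian of $C$ and $\Theta\subset\Pic^{g-1}(C)$ its theta divisor. The Prym variety is $P=(1-\sigma)J$ with the restricted polarization; we do not divide this polarization by $2$ when $r=2$.

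We use the following facts (\cite{Mum}, \cite[Chapter~12]{BL}). The map $\pi^*$ is injective, $P=\ker\Nm$, and the kernel of the dual map $J\to\hat P$ is $\pi^*J(C_0)$. The dimension of $P$ is $h-1+r/2$, and its polarization has type $(1,\dots,1,2,\dots,2)$ with $h$ twos. In particular
\[
P^c:=\{F\in\Pic^{g-1}(C)\mid F\otimes\sigma^*F\cong K_C\}=\Nm^{-1}(K_{C_0}\otimes\delta)
\]
is a translate of $P$.

\subsection{The CKP equation and the main theorem}

The CKP hierarchy consists of the odd KP flows on Lax operators $L=\p+u\p^{-1}+\cdots$ with $L^*=-L$. Let $f$ be the logarithm of the KP tau function at $t_2=t_4=\cdots=0$, and denote $\p/\p t_n$ by a subscript $n$. Then $u=f_{11}$, and the bosonic tau function $\tau_0$ of \cite{LOS} is $e^{-f/2}$. The zero curvature equation for $t_3$ and $t_5$ is the {\it CKP equation}
\begin{equation}\label{ckp}
\Big(9f_{15}-5f_{33}-5f_{1113}-15f_{11}f_{13}+f_{111111}+15f_{11}f_{1111}+15f_{11}^3+\tfrac{45}{4}f_{111}^2\Big)_1=0 .
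\end{equation}

Let $X=\CC^d/\Lambda$, $d\ge1$, be an abelian variety with an ample line bundle $\mathcal L$ of class $\ell$. Let $\theta$ be a nonzero section of $\mathcal L$, regarded as a theta function on $\CC^d$, and let $D$ be its divisor. For $U\in\CC^d$ we denote the derivative along $U$ by $\p$ or by a prime. We call the pair $(\theta,U)$ {\it nondegenerate} if
\begin{itemize}
\item[(N1)] the common zeros of $\theta$ and $\p\theta$ have codimension at least $2$;
\item[(N2)] no nonzero translation of $X$ preserves $D$.
\end{itemize}
Condition (N1) says that $D$ is reduced and has no component invariant under $\CC U$. It holds for every $U\neq0$ if $D$ is reduced and irreducible. Condition (N2) says that $\Lambda$ is the full period lattice of $D$. These conditions replace indecomposability in Novikov's conjecture.

\begin{theorem}\label{main}
Let $(X,\mathcal L)$ be a polarized abelian variety of type $(1,\dots,1,2,\dots,2)$, where either entry may be absent. The following are equivalent.
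\begin{itemize}
\item[\rm(i)] $(X,\mathcal L)$ is the Prym variety of a ramified double covering of smooth curves.
\item[\rm(ii)] There are a nondegenerate pair $(\theta,U)$, vectors $V$, $\tilde V$ and a quadratic form $Q$ such that
\[
f=Q(t_1,t_3,t_5)+\log\theta(Z+t_1U+t_3V+t_5\tilde V)
\]
solves the CKP equation \eqref{ckp} for all $Z$.
\item[\rm(iii)] There are a nondegenerate pair $(\theta,U)$ and a vector $V$ such that
\begin{equation}\label{div}
4\theta'\,\p_V\theta-4\theta'\theta'''+3(\theta'')^2=0\qquad\mbox{on } D .
\end{equation}
\end{itemize}
Moreover, for every pair $(\theta,U)$ as in {\rm(ii)} or {\rm(iii)} there are a ramified double covering and an isomorphism $X\to P^c$ which takes $D$ to $\Theta\cap P^c$ and takes $U$ to a tangent vector of the Abel image of $C$ at a ramification point.
\end{theorem}

\subsection{The equation on the divisor}

Call a point of $D$ {\it regular} if $\theta'\ne0$ there. By (N1), a function which is holomorphic off $D$ and at the regular points of $D$ is holomorphic everywhere. Near a regular point $D$ has a unique local equation $y$ with $\p y=1$. A function with poles on $D$ then has a Laurent expansion in $y$ whose coefficients are killed by $\p$. Note that $\p$ also kills $\p_Vy$. Write $\theta=ye^q$ and
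\begin{equation}\label{u}
u:=\p^2\log\theta=-y^{-2}+u_0+u_1y+u_2y^2+\cdots .
\end{equation}
On $D$ we have $\theta'=e^q$, $\theta''=2q'e^q$, $\theta'''=3(u_0+q'^2)e^q$ and $\p_V\theta=e^q\p_Vy$. Hence (\ref{div}) is equivalent to
\begin{equation}\label{pole}
\p_Vy=3u_0 .
\end{equation}
For elliptic solutions this is the first order equation of motion of the poles found in \cite{KZ}.

Now assume (ii). Then $f_{11}=u+c$ with a constant $c$. The coefficient of $y^{-4}$ inside the brackets of (\ref{ckp}) is
\[
30\,\p_Vy-15\,\p_Vy-90(u_0+c)+45(u_0+c)=15\big(\p_Vy-3u_0-3c\big).
\]
It must vanish, so (\ref{pole}) holds for the vector $V-3cU$. Thus (ii) implies (iii), with the same pair $(\theta,U)$.

\subsection{The tau function of a Prym variety}

We show that (i) implies (ii). Choose a fixed point $\infty$ of $\sigma$ and a local parameter $k^{-1}$ there with $\sigma^*k=-k$. Let $U_n\in H^1(C,\OO)=\Lie J$ be the class of $k^n$, so that $\sigma U_n=(-1)^nU_n$. Choose an origin in $P^c$, and let $\vartheta$ be the theta function of $\Theta$ in the Appell--Humbert normalization. We need two facts from \cite[Sections~8 and~9]{SW}. First, for every $Z$
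\[
\tau_Z(t)=e^{Q(t)}\vartheta\Big(Z+\sum t_nU_n\Big)
\]
is a KP tau function, where the quadratic form $Q$ depends only on $(C,\infty,k)$. Second, if $\deg t_n=n$, then the lowest homogeneous part of $\tau_Z$ is a nonzero multiple of a Schur function $s_\nu(t)$.

Since $s_\nu(t_1,0,0,\dots)\ne0$, no line parallel to $U_1$ lies in $\Theta$. So we may take the origin in $P^c\setminus\Theta$. The involution $F\mapsto K_C\otimes\sigma^*F^{-1}$ preserves $\Theta$ and becomes the linear map $-\sigma$. As $\vartheta(0)\neq0$, we get
\begin{equation}\label{even}
\vartheta(-\sigma Z)=\vartheta(Z).
\end{equation}
Since $\sigma$ identifies $(C,\infty,k)$ with $(C,\infty,-k)$, the form $Q$ contains no product of an odd and an even time. Hence for $Z\in\Lie P$ the function $\tau_Z$ is unchanged when all even times change sign. Such a KP tau function gives a solution of the CKP hierarchy \cite{DJKM}, \cite[Section~2.3]{KZ}. So $\theta:=\vartheta|_{\Lie P}$ solves (\ref{ckp}) with the vectors $U=U_1$, $U_3$, $U_5$. It remains to check nondegeneracy.

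No component of $D$ is invariant under $\CC U$. At a general point $Z$ of a component of multiplicity $m$, the lowest part of $\tau_Z(t_1,0,t_3,0,\dots)$ is therefore a multiple of $t_1^m$. Changing the signs of the even times transposes $\nu$, so $\nu$ is self-conjugate. Its diagonal hook lengths $h_1>h_2>\cdots$ are odd, and by the Murnaghan--Nakayama rule $s_\nu$ contains the monomial $t_{h_1}t_{h_2}\cdots$. This monomial must be $t_1^m$, so $m=1$. This proves (N1); compare \cite{KrI}.

For $p\in C$ put $I(p)=\int_\infty^p\in\Lie J$ and $\beta=I(p)-\sigma I(p)\in\Lie P$. Fay's identity \cite[Chapter~IIIb, \S3]{Tata} for three distinct points $p$, $\sigma p$, $\infty$ reads
\[
c_2\,\vartheta(Z+I(p))\,\vartheta(Z-\sigma I(p))=\vartheta(Z)\vartheta(Z+\beta)\Big(\p\log\frac{\vartheta(Z+\beta)}{\vartheta(Z)}-c_1\Big),
\]
where $c_1$ and $c_2\neq0$ do not depend on $Z$. For $Z\in\Lie P$ the left side is $c_2\vartheta(Z+I(p))^2$ by (\ref{even}), and the right side involves only $\theta$. Suppose that translation by $a\in\Lie P$ preserves $D$. Then $\theta(Z+a)=e^{l(Z)}\theta(Z)$ with $l$ affine linear, and we obtain
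\[
\vartheta(Z+a+I(p))^2=e^{l(Z)+l(Z+\beta)}\,\vartheta(Z+I(p))^2 .
\]
By Riemann's theorem, if $\vartheta(Z)\neq0$ then the divisor of $p\mapsto\vartheta(Z+I(p))$ determines $Z\in J$. Hence $a$ is a period, which proves (N2).

\section{A CKP wave function on the abelian variety}\label{S3}

The rest of the paper is the proof that (iii) implies (i) and the last assertion of the theorem. In this section and the next we assume only (N1) and (\ref{div}). The type of the polarization is arbitrary.

\subsection{Admissible series}

Let $v=\sum_{s\ge s_0}v_sk^{-s}$ be a formal series whose coefficients are meromorphic on an open subset of $\CC^d$. We call $v$ {\it admissible} if all $\theta v_s$ are holomorphic and, near every regular point,
\begin{equation}\label{adm}
(\p+k)(yv)=0\qquad\mbox{on } y=0 .
\end{equation}
If $v_s=A_sy^{-1}+B_s+O(y)$, this means that $A_{s+1}+B_s=0$ for all $s$. Thus each coefficient determines the principal part of the next one, and {\it the leading coefficient of an admissible series is holomorphic}. Admissibility is preserved under multiplication by series with holomorphic coefficients killed by $\p$. Put
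\[
M=\p^3+3u\p+\tfrac32u'-\p_V,\qquad M_k=3k^2\p+3k(\p^2+u)+M .
\]

\begin{lemma}\label{local}
If $v$ is admissible, then so is $M_kv$.
\end{lemma}

\begin{proof}
Let $\eta=c_{-1}y^{-1}+c_1y+c_2y^2+\cdots$ have no constant term. By (\ref{u}), the coefficients of $y^{-4}$, $y^{-3}$, $y^{-2}$ and $y^0$ in $M\eta$ are
\[
0,\qquad 0,\qquad c_{-1}(\p_Vy-3u_0),\qquad c_1(3u_0-\p_Vy).
\]
By (\ref{pole}), $M$ preserves Laurent series in $y$ with at most a simple pole and no constant term. The series $v$ is admissible exactly when $e^{ky}v$ is of this kind. The lemma follows from $M(e^{ky}v)=e^{ky}(M_k+k^3-k\,\p_Vy)v$.
\end{proof}

\subsection{A quasi-periodic wave function}

Let $A\subset X$ be the Zariski closure of $\CC U$, and let $\Sigma=\{Z\mid Z+A\subset D\}$. By (N1), $\Sigma$ has codimension at least $2$. If $Z\notin\Sigma$, then $\theta(Z+xU)$ does not vanish identically in $x$. Put $Y=(X\setminus\Sigma)/A$.

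For a small ball $\Delta\subset Y$, a component of its preimage in $\CC^d$ is a product $\tilde\Delta=\Lie A\times\Delta$, on which $\Lambda_A=\Lambda\cap\Lie A$ acts. We say that a function $\rho$ on $\tilde\Delta$ has {\it antilinear periods} if $\rho(Z+\lambda)-\rho(Z)=a(\lambda)$ for $\lambda\in\Lambda_A$, where $a$ is an antilinear form on $\Lie A$ with coefficients in $\OO(\Delta)$. These forms make up $H^1(A\times\Delta,\OO)$, and one has two standard facts.
\begin{itemize}
\item[(F1)] A holomorphic function with antilinear periods lies in $\OO(\Delta)$.
\item[(F2)] Every $\Lambda_A$-periodic distribution of principal parts on $\tilde\Delta$ comes from a meromorphic function with antilinear periods.
\end{itemize}

\begin{proposition}\label{wave}
There is a series $a(\lambda,k)=\sum_{s\ge1}a_s(\lambda)k^{-s}$ of constant antilinear forms such that on every $\tilde\Delta$ there is an admissible series
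\begin{equation}\label{bloch}
w=1+\sum_{s\ge1}\xi_sk^{-s},\qquad w(Z+\lambda,k)=e^{a(\lambda,k)}w(Z,k),\quad\lambda\in\Lambda_A .
\end{equation}
It is unique up to a factor in $1+k^{-1}\OO(\Delta)[[k^{-1}]]$. Moreover $M_kw=c(k)w$ for some $c\in k\,\OO(\Delta)[[k^{-1}]]$.
\end{proposition}

\begin{proof}
If two such series are given, the first nonzero coefficient of their difference is holomorphic and periodic, so it lies in $\OO(\Delta)$. This gives uniqueness, also modulo any power of $k^{-1}$.

We prove existence by induction, for all $\Delta$ at once. Suppose that $a_1,\dots,a_n$ and $w_n=1+\dots+\xi_nk^{-n}$ are found, so that $A_{s+1}+B_s=0$ for $s<n$ and (\ref{bloch}) holds modulo $k^{-n-1}$. Near each regular point extend $w_n$ to an admissible series $\tilde w$, with next coefficient $\tilde\xi$.

For any $c\in k\,\OO(\Delta)[[k^{-1}]]$ the series $(M_k-c)\tilde w$ is admissible, and its coefficient of $k^{2-j}$ involves only the coefficients of $\tilde w$ up to that of $k^{-j}$. Suppose that it begins with $k^{2-j}$, where $1\le j\le n$. The leading coefficient is then defined on all of $\tilde\Delta$, holomorphic and periodic. So it lies in $\OO(\Delta)$ and can be absorbed in $c$. We may therefore assume that
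\[
(M_k-c)\tilde w=(3\p\tilde\xi+R)k^{1-n}+\cdots ,
\]
where $R$ is defined on all of $\tilde\Delta$, has poles only on $D$, and $3\p\tilde\xi+R$ is holomorphic. In particular $R$ has no residue at regular points along lines parallel to $U$.

Near any point of $D\cap\tilde\Delta$ take coordinates $(x,z)$ with $\p=\p/\p x$ on a polydisc such that $\theta\neq0$ for $|x|=\varepsilon$. For general $z$ all zeros of $\theta$ in the $x$-disc are regular points. So the integrals of $R\,dx$ over closed loops vanish for general $z$, and by continuity for all $z$. Hence $\eta=-\frac13\int_\varepsilon^xR\,dx$ is single-valued and holomorphic off $D$. At regular points $\eta-\tilde\xi$ is holomorphic, so $\theta\eta$ is holomorphic on the polydisc. Thus the principal part prescribed for $\xi_{n+1}$ by (\ref{adm}) extends over all of $D\cap\tilde\Delta$.

This prescribes the principal part of the coefficient $\rho$ of $k^{-n-1}$ in $\log w$, since $\rho-\xi_{n+1}$ is a polynomial in $\xi_1,\dots,\xi_n$. That principal part is $\Lambda_A$-periodic, because $\tilde w(Z)$ and $\exp\big(-\sum_{s\le n}a_s(\lambda)k^{-s}\big)\tilde w(Z+\lambda)$ are both admissible extensions of $w_n(Z)$. By (F2) we find $\rho$, with antilinear periods $a_{n+1}$, and by (F1) $a_{n+1}$ is uniquely determined.

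Multiplying $w_n$ by a series with coefficients in $\OO(\Delta)$ does not change the principal part of $\rho$. So the forms $a_{n+1}$ for the different $\Delta$ glue to a holomorphic map on $Y$. The complement of $Y$ in $X/A$ has codimension at least $2$, so $a_{n+1}$ is constant. This completes the induction. The absorption argument above, applied to $w$ itself, gives $M_kw=cw$.
\end{proof}

\subsection{The bilinear identity}

Let $W=1+\sum\xi_s\p^{-s}$. A star denotes the formal adjoint, with $\p^*=-\p$ and $\p_V^*=-\p_V$. Then $M^*=-M$, and $M_kw=cw$ becomes
\begin{equation}\label{dress}
MW=W\big(\p^3+c(\p)-\p_V\big).
\end{equation}

\begin{lemma}
One can choose $w$ so that $W^*W=1$.
\end{lemma}

\begin{proof}
Let $N=W^*W=1+m\p^{-n}+\cdots$ with $m\ne0$. Since $N^*=N$, the number $n$ is even. From (\ref{dress}) and its adjoint,
\[
\big(c(\p)+c(-\p)\big)N=\big[\p^3+c(\p)-\p_V,\,N\big]=3m'\p^{2-n}+\cdots .
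\]
So $m'\in\OO(\Delta)$, and $m$ has no poles. By (\ref{bloch}), $N(Z+\lambda)=e^{a(\lambda,-\p)}N(Z)e^{a(\lambda,\p)}$, so $m$ has the antilinear periods $2a_n$. By (F1), $m\in\OO(\Delta)$. Replace $w$ by $(1-\frac12mk^{-n})w$ and repeat.
\end{proof}

With this normalization $w$ is unique up to a factor $e(k)$ with $e(k)e(-k)=1$. Hence
\[
L=W\p W^{-1},\qquad \chi=k+\p\log w,\qquad G=w(k)w(-k)
\]
are periodic and independent of all choices. Their coefficients are meromorphic on $X\setminus\Sigma$, and they extend to meromorphic functions on $X$ with poles only on $D$. We have $L^*=-L$ and $[M,L]=0$. The coefficients of $G$ lie in $H^0(X,\OO(2D))$, and those of $\chi G=(\p+k)w(k)\cdot w(-k)$ lie in $H^0(X,\OO(3D))$.

Put $\chi_j=w^{-1}(\p+k)^jw=(\p+\chi)^j1=k^j+\cdots$. Let $\Res_k$ and $\Res_\p$ denote the coefficients of $k^{-1}$ and $\p^{-1}$. For operators $Q_1$, $Q_2$ with symbols $Q_1(k)$, $Q_2(k)$ one has $\Res_kQ_1(k)Q_2(-k)=\Res_\p Q_1Q_2^*$, as is checked on monomials. So for $f\in\CC((k^{-1}))$
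\begin{equation}\label{bil}
\Res_k f(k)\,\chi_i(k)\chi_j(-k)\,G=(-1)^j\Res_\p\,\p^if(L)\,\p^j,\qquad i,j\ge0 .
\end{equation}
For $f=1$ the right side vanishes. This is the CKP bilinear identity.

\subsection{The spectral curve}

Let $\cA\subset\CC((k^{-1}))$ be the algebra of all $f$ for which $f(L)$ is a differential operator.

\begin{lemma}
$\cA$ contains elements of all sufficiently large degrees in $k$.
\end{lemma}

\begin{proof}
The equations $\Res_kfG=\Res_kf\chi G=0$ are finitely many linear conditions on $f$. So they have polynomial solutions of all large degrees. By (\ref{bil}) they say that the negative part of $f(L)$ is $f(L)_-=b\,\p^{-j}+\cdots$ with $j\ge3$. The operator
\[
-[M,f(L)_+]=[M,f(L)_-]=3b'\p^{2-j}+\cdots
\]
is differential and of negative order, hence zero. So $b'=0$, the function $b$ has no poles, and it is a constant. Replace $f$ by $f-bk^{-j}$ and repeat. The limit lies in $\cA$.
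\end{proof}

No nonzero element of $\cA$ has negative degree. If $f\in\cA$ has degree $n>0$, then $\cA$ is a free $\CC[f]$-module of rank $n$. So the fraction field of $\cA$ is the function field of a smooth projective curve $C$, and the degree defines a point $\infty\in C$. This point is the only pole of $f$, and $k^{-1}$ is a formal parameter at it. The normalization of $\cA$ is $\OO(C\setminus\infty)$, so $\cA$ contains a nonzero ideal of this ring. Since $L^*=-L$, the substitution $k\mapsto-k$ preserves $\cA$. It defines an involution $\sigma$ of $C$ which fixes $\infty$.

Let $\KK=\CC(X)$ and $\WW=\bigoplus_{j\ge0}\KK\chi_j\subset\KK((k^{-1}))$. If $f\in\cA$ is monic of degree $n$ and $f(L)=\p^n+\sum_{j<n}q_j\p^j$, then
\begin{equation}\label{ric}
f=\chi_n+\sum_{j<n}q_j\chi_j .
\end{equation}
Applying powers of $\p+\chi$, we see that $\WW$ is a module over $\KK\otimes\cA$. It contains $\KK\otimes\cA$ with finite codimension. Hence some nonzero element of $\KK\otimes\cA$ multiplies $\chi$ into $\KK\otimes\cA$, and {\it $\chi$ is a rational function on $X\times C$}.

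By (\ref{bil}), the residue of $fG\,dk$ vanishes for all $f$ in a nonzero ideal of $\OO(C\setminus\infty)$. By Serre duality,
\[
\Omega:=G\,dk
\]
is a rational differential on $C$ with values in $H^0(X,\OO(2D))$. It satisfies
\begin{equation}\label{Om}
\sigma^*\Omega=-\Omega,\qquad \p\Omega=(\chi+\sigma^*\chi)\,\Omega .
\end{equation}

\section{The wave function on the spectral curve}\label{S4}

In this section we turn $w$ into a section of a line bundle on $X\times C$, and we compare $D$ with the theta divisor of $C$. The two projections are denoted by $p_X$ and $p_C$. A divisor is called {\it invariant} if it is invariant under $\CC U$.

\subsection{A line bundle with a connection}

We first find the poles of $\chi$. Along $X\times\infty$ we have $\chi=k+O(k^{-1})$. Let $E$ be any other prime divisor of $X\times C$. There are three cases.

(a) $E$ is invariant. Then $f$ and the $q_j$ in (\ref{ric}) have no pole along $E$, and $\p$ does not raise the order of a pole along $E$. If $\chi$ had a pole, the term $\chi^n$ of $\chi_n$ could not cancel. So $\chi$ has no pole along $E$.

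(b) $E$ is not invariant and does not lie in $D\times C$. Take a line parallel to $U$ through a general point $(Z,p)$ of $E$. By (\ref{ric}), $\exp\int\chi\,dx$ is killed by $f(L)-f(p)$, a monic operator with holomorphic coefficients. So it is holomorphic. Hence $\chi$ has at most a simple pole, and its residue in $x$ is an integer $n_E\ge0$.

(c) $E$ is a component of $D\times C$. In the completed local ring at $(Z,\infty)$, with $Z$ a regular point of $D$, we have $\chi+y^{-1}=(\p+k)(yw)/(yw)$. The numerator is divisible by $y$ by (\ref{adm}). The denominator is not, because $\xi_1=-y^{-1}+\cdots$. Therefore
\begin{equation}\label{van}
\chi+y^{-1}\quad\mbox{vanishes along } E .
\end{equation}

Put $\DD=\sum n_EE$, summed over case (b). Let $\NN=\OO(\DD-D\times C)$, and let $\psi$ be its canonical rational section. By (a)--(c), the formula $\nabla\psi=\chi\psi$ defines a connection on $\NN$ in the direction $U$ which is holomorphic off $X\times\infty$. Along $X\times\infty$ it has a simple pole, with the same principal part as $k$.

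\begin{proposition}
The restriction of $\DD$ to $X\times\infty$ is $D$. There is a $\sigma$-invariant divisor $\fc$ on $C\setminus\infty$ such that
\begin{equation}\label{pair}
\NN\otimes\sigma^*\NN\cong p_C^*K_C(2\infty+\fc),\qquad \psi\otimes\sigma^*\psi\mapsto\Omega .
\end{equation}
This isomorphism takes the product connection to the trivial one.
\end{proposition}

\begin{proof}
By (\ref{Om}), the order of $\Omega$ along a non-invariant prime divisor is the residue of $\chi+\sigma^*\chi$. Hence
\[
\dv\Omega=\DD+\sigma\DD-2\,D\times C-X\times(2\infty+\fc)+E,
\]
where the components of $E$ are invariant and map onto $C$. The divisor $E$ is effective, because $\Omega$ takes values in $H^0(X,\OO(2D))$. Since $G=1$ at $k=\infty$, restriction to $X\times\infty$ gives $2\DD_\infty+E_\infty=2D$. But $D$ has no invariant component. So $E_\infty=0$, $E=0$ and $\DD_\infty=D$. The rest follows from (\ref{Om}).
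\end{proof}

Thus $\psi$ trivializes $\NN$ on $X\times\infty$, and the set $\Sigma$ plays no further role. The bundle $\NN$ defines a morphism and a homomorphism
\[
\alpha\colon C\to\hat X,\quad p\mapsto\NN|_{X\times p},\qquad\qquad i\colon X\to J,\quad Z\mapsto\NN_Z\otimes\NN_0^{-1},
\]
where $\NN_Z=\NN|_{Z\times C}$. The homomorphism $\alpha_*\colon J\to\hat X$ induced by $\alpha$ is, up to sign, the dual $\hat\imath$ of $i$. The derivative $i(U)\in H^1(C,\OO)$ is the obstruction to a holomorphic connection in the direction $U$. So, up to sign, it is the class of $k$, which is tangent to the Abel image of $C$ at $\infty$.

\subsection{A Lagrangian subsheaf}

We work over the generic point of $X$. Let $\EE$ be the space of sections of $\NN$ on $C_\KK\setminus\infty$. Dividing by $\psi$, we regard it as a subspace of $\KK((k^{-1}))$. Then $\WW\subset\EE$ is the span of the sections $\nabla^j\psi$. Consider the skew form
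\[
\langle v_1,v_2\rangle=\Res_kv_1(k)v_2(-k)G .
\]
By (\ref{bil}), $\WW$ is isotropic. It is complementary to $k^{-1}\KK[[k^{-1}]]$, and a series of degree $-j-1$ pairs nontrivially with $\chi_j$. Hence $\WW^\perp=\WW$. By (\ref{pair}) and the residue theorem, $\EE(-\fc)$ is orthogonal to $\EE$. Therefore
\[
\EE(-\fc)\subset\WW\subset\EE ,
\]
and in particular {\it $\fc$ is effective}. Put
\[
H=p_{X*}\big(\NN|_{X\times\fc}\big).
\]
This is a vector bundle on $X$ with generic fibre $\EE/\EE(-\fc)$. It is a module over the finite-dimensional algebra $\OO_\fc$, and generically it is generated by $\psi$ over this algebra. The sum of the residues at the points of $\fc$ defines a nondegenerate skew form on $H$, by (\ref{pair}).

Let $S\subset H$ be the saturated subsheaf with generic fibre $\WW/\EE(-\fc)$. It is stable under $\nabla$, and its generic fibre is Lagrangian and contains $\psi$.

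We call a vector bundle {\it homogeneous} if it has a filtration whose quotients are line bundles in $\Pic^0$. The bundle $H$ is homogeneous. Intersecting a subsheaf $F$ of a homogeneous bundle with such a filtration, we see that $-c_1(F)$ is the class of an effective divisor. So
\begin{equation}\label{nef}
-c_1(F)\ge0 .
\end{equation}

\subsection{The class of the divisor}

\begin{proposition}\label{cl}
Put $\ell_S=-c_1(S)$. Then
\begin{equation}\label{class}
\ell=i^*[\Theta]+\ell_S,\qquad \ell_S\ge0,\qquad U\in\ker\ell_S .
\end{equation}
If $\fc=0$, then $Z\mapsto\NN_Z(-\infty)$ maps $X$ to $P^c$, and $D$ is the pull-back of $\Theta$.
\end{proposition}

\begin{proof}
For large $n$ let $\EE_n=p_{X*}\NN(n\infty)$. This bundle maps onto $H$, and $c_1(\EE_n)=-i^*[\Theta]$ by \cite[Chapter~VII, \S4]{ACGH}. The preimage $\WW_n\subset\EE_n$ of $S$ has the generic basis $\psi,\nabla\psi,\dots,\nabla^n\psi$. Consider the map of sheaves of rank $n+1$
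\begin{equation}\label{map}
\WW_n\to p_{X*}\big(\NN(n\infty)/\NN(-\infty)\big).
\end{equation}
The target has trivial determinant. We claim that the determinant of (\ref{map}) has divisor $D$.

Off $D$ the sections $\nabla^j\psi=(k^j+\cdots)\psi$ are holomorphic and map to a basis, so the determinant is a unit. Near a regular point of $D$ put $s=y\psi$ and $\tilde s=(\chi+y^{-1})\psi$. By (\ref{van}) both are holomorphic sections of $\WW_n$. At a general point $Z$ of a component of $D$, the section $s$ is not identically zero on $Z\times C$ and has no pole at $\infty$. The section $\nabla^j\tilde s$ has a pole of order exactly $j+1$ at $\infty$, with leading coefficient $\psi|_{X\times\infty}$. So $s,\tilde s,\nabla\tilde s,\dots,\nabla^{n-1}\tilde s$ is a local basis of $\WW_n$. In this basis (\ref{map}) is triangular with diagonal $(y,1,\dots,1)$. This proves the claim.

Since $\EE_n/\WW_n=H/S$ and $c_1(H)=0$, we obtain $\ell=-c_1(\WW_n)=i^*[\Theta]+\ell_S$. By (\ref{nef}), $\ell_S\ge0$. The connection $\nabla$ induces a holomorphic connection on $\det S$ in the direction $U$, so $U\in\ker\ell_S$.

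If $\fc=0$, then $\NN_Z(-\infty)\in P^c$ by (\ref{pair}). Also $\WW_n=\EE_n$, so (\ref{map}) is a complex which computes the cohomology of $\NN_Z(-\infty)$. Its determinant defines the pull-back of $\Theta$.
\end{proof}

\begin{remark}
If $\CC U$ is Zariski dense in $X$, then (\ref{class}) gives $\ell=i^*[\Theta]$ for a polarization of any type.
\end{remark}

\section{Polarizations of type $(1,\dots,1,2,\dots,2)$}\label{S5}

In this section we prove that $\fc=0$. The assumption on the type says precisely that
\[
\mu:=2\phi_\ell^{-1}\colon\hat X\to X
\]
is a homomorphism. We shall twice use the following observation. {\it If all eigenvalues of an endomorphism of an abelian variety lie in $[-1,1]$, then they lie in $\{-1,0,1\}$.} Indeed, the product of its nonzero eigenvalues on the lattice is a nonzero integer.

\subsection{The involution of the Jacobian}

Let $X'\subset X$ be the abelian subvariety with $\Lie X'=\ker\ell_S$. Then $U\in\Lie X'$.

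\begin{proposition}\label{inv}
We have $i\mu\hat\imath=1-\sigma$ on $J$. The map $i\colon X'\to P$ is an isogeny, $i$ kills the orthogonal complement of $\Lie X'$, and $\mu\hat\imath(J)=X'$.
\end{proposition}

\begin{proof}
Let $i^\dagger$ be the adjoint of $i$ on Lie algebras with respect to $\ell$ and $[\Theta]$. Then $\mu\hat\imath=2i^\dagger$. By (\ref{class}), $0\le i^\dagger i\le1$, and the eigenspace of $i^\dagger i$ for the eigenvalue $1$ is $\Lie X'$. In particular $i(U)\ne0$, so $g\ge1$.

The self-adjoint endomorphism $T=1-i\mu\hat\imath=1-2ii^\dagger$ of $J$ has its eigenvalues in $[-1,1]$, and $Ti(U)=-i(U)$. So $T^2$ is a nonzero self-adjoint idempotent. A Jacobian is indecomposable, hence $T^2=1$, and $T$ is an automorphism of $(J,\Theta)$.

If $g=1$, then $T=-1=\sigma$. If $g\ge2$, Torelli's theorem gives $T=\pm s$ for an automorphism $s$ of $C$. It fixes the canonical image of $\infty$. Composing with the hyperelliptic involution if necessary, we may assume that $s(\infty)=\infty$. The derivative of $s$ at $\infty$ is then $\mp1$. An automorphism of finite order is determined by its derivative at a fixed point. So either $s=\sigma$ and $T=\sigma$, or $s=1$ and $T=-1$. In the second case $i$ is surjective. Since $\sigma i=-i$ by (\ref{pair}), we again get $T=\sigma$.

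Thus $ii^\dagger=\frac12(1-\sigma)$ is the orthogonal projection onto $\Lie P$. Then $i^\dagger i$ is the orthogonal projection onto $\Lie X'$, and the other assertions follow.
\end{proof}

\subsection{Bloch multipliers}

Let $\mathcal V$ be the space of anti-invariant differentials in $H^0(C,K_C(2\infty))$. It is the pull-back of $H^0(C_0,K_{C_0}\otimes\delta(\pi\infty))$ and has dimension $\dim P+1$. This line bundle on $C_0$ has degree $2h-1+r/2$, so it stays nonspecial after removing $r/2$ or fewer points. Hence:
\begin{itemize}
\item[(V1)] the differentials in $\mathcal V$ have no common zero on $C\setminus\infty$;
\item[(V2)] their values can be prescribed at any $r/2$ or fewer fixed points of $\sigma$ other than $\infty$.
\end{itemize}

Let $\GG$ be the group of line bundles in $\Pic^0(X')$ with a holomorphic connection in the direction $U$. It is a complex Lie group, an extension of $\hat X'$ by $\CC$. The pair $(\NN,\nabla)$ gives a holomorphic map
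\[
\gamma\colon C\setminus\infty\to\GG ,
\]
which lifts the restriction $\alpha'\colon C\to\hat X'$ of $\alpha$. By (\ref{pair}), $\gamma\sigma=-\gamma$. The map $\alpha'_*\colon J\to\hat X'$ is surjective, $\dim X'=\dim P$, and $\nabla$ has a simple pole at $\infty$. Therefore the pull-backs under $\gamma$ of the invariant $1$-forms of $\GG$ are exactly the elements of $\mathcal V$.

\begin{lemma}\label{inj}
If $\gamma(p)=\gamma(q)$ and $p\ne q$, then $p$ and $q$ are fixed points of $\sigma$.
\end{lemma}

\begin{proof}
The kernel of $\hat X\to\hat X'$ is connected, with Lie algebra $\phi_\ell((\Lie X')^\perp)$. By Proposition~\ref{inv} it is killed by $i\mu$. So there is a homomorphism $b\colon\hat X'\to P$ with $b\alpha'_*=1-\sigma$. Since $\alpha'_*$ is surjective and $\alpha'_*\sigma=-\alpha'_*$, we have $\alpha'_*b=2$.

Let $\zeta$ be a path from $q$ to $p$ in $C\setminus\infty$. Its image is a loop, of class $\nu\in H_1(\GG,\mathbb Z)=H_1(\hat X',\mathbb Z)$. Let $\zeta'$ be a cycle in $C\setminus\infty$ which represents $b_*\nu$. Its class is anti-invariant, and $\gamma_*\zeta'=2\nu$. So the integrals over $\zeta-\sigma\zeta-\zeta'$ vanish for all elements of $\mathcal V$ and for all invariant holomorphic differentials. Together these span $H^0(C,K_C(2\infty))$. By Abel's theorem with modulus $2\infty$ \cite[Chapter~V]{Se}, there is a rational function $f$ such that
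\[
\dv f=p+\sigma q-q-\sigma p,\qquad f=1+O(k^{-2})\quad\mbox{at }\infty .
\]
Suppose that $f$ is not constant. Then it has degree $2$ and is ramified at $\infty$. Its covering involution fixes $\infty$, so it equals $\sigma$. Then $\dv f$ is both invariant and anti-invariant under $\sigma$, which is absurd. Hence $p+\sigma q=q+\sigma p$, and the lemma follows.
\end{proof}

\begin{lemma}\label{count}
A fibre of $\alpha\colon C\to\hat X$ contains at most $r/2$ fixed points of $\sigma$ other than $\infty$.
\end{lemma}

\begin{proof}
Regard $i$ as a surjection $i_0\colon X\to P$, and let $K$ be the finite kernel of $\hat\imath_0\colon\hat P\to\hat X$. By Proposition~\ref{inv}, $i_0\mu\hat\imath_0=2\phi_P^{-1}$, where $\phi_P$ is the polarization of $P$. This isogeny has degree $4^{\dim P-h}=2^{r-2}$. It factors through $\hat P\to\hat P/K$ on one side and through the dual of this isogeny on the other. Hence $|K|^2\le2^{r-2}$.

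Let $p_1,\dots,p_n\ne\infty$ be distinct fixed points in one fibre. To a subset $I\subset\{1,\dots,n\}$ of even size attach the class of $\sum_{j\in I}(p_j-p_1)$ in $\hat P=J/\pi^*J(C_0)$. This is a homomorphism from the group of even subsets, of order $2^{n-1}$, to $K$. Suppose that $I$ is in its kernel. Then $\sum_{j\in I}p_j-\pi^*E=\dv f$ for some divisor $E$ and function $f$, and $\sigma^*f=\pm f$. So the orders of $f$ at all fixed points have the same parity. The order at $\infty$ is even, hence $I$ is empty. Thus $2^{n-1}\le|K|\le2^{r/2-1}$.
\end{proof}

\subsection{A module structure on $S$}

Let $\OO'\subset\OO_\fc$ be the subalgebra of pull-backs under $\gamma$ of germs of functions on $\GG$ along the finite set $\gamma(\fc)$. It contains the characteristic function of each fibre of $\gamma$. For every $\omega\in\mathcal V$ it also contains the primitive $v_\omega$ of $\omega$ which vanishes at all points of $\fc$.

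\begin{lemma}\label{mod}
$S$ is stable under $\OO'$.
\end{lemma}

\begin{proof}
It is enough to check this on a general coset $Z+X'$. Outside codimension $2$ in this coset, $S$ restricts to a subbundle of $H_Z=H|_{Z+X'}$. Let $S_Z\subset H_Z$ be its saturation. Then $c_1(S_Z)=0$ by the definition of $X'$.

We show first that $S_Z$ is homogeneous. Intersect it with a filtration of $H_Z$ whose quotients lie in $\Pic^0$. By (\ref{nef}) all graded pieces have $c_1=0$. The first nonzero intersection $S_1$ is saturated of rank one, so it is a line bundle in $\Pic^0$. It maps nontrivially, hence isomorphically, to a graded piece of $H_Z$. So $H_Z/S_1$ is again homogeneous, and we conclude by induction on the rank.

Let $\mathcal P$ be the Poincar\'e bundle on $X'\times\hat X'$. By Mukai's theorem \cite{Muk}, the functor $\Phi(\mathcal F)=p_{1*}(\mathcal P\otimes p_2^*\mathcal F)$ is an equivalence from sheaves of finite length on $\hat X'$ to homogeneous bundles on $X'$. We have $H_Z=\Phi(\alpha'_*(\NN_Z|_\fc))$. So $S_Z=\Phi(\mathcal F)$ for an $\OO_{\hat X'}$-submodule $\mathcal F$ of $\alpha'_*(\NN_Z|_\fc)$. Thus $S_Z$ is stable under the pull-backs of germs of functions on $\hat X'$.

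Choose a holomorphic section of $\GG\to\hat X'$ near $\alpha'(\fc)$. It gives an $\OO_{\hat X'}$-linear connection $\nabla^0$ on $\mathcal P$ in the direction $U$, and $\nabla^0$ preserves $\Phi(\mathcal F)$. On $H_Z$ we have $\nabla=\nabla^0+\kappa$, where $\kappa\in\OO_\fc$ is the fibre coordinate of $\gamma$. Since $\nabla$ preserves $S_Z$, so does $\kappa$. The germs from $\hat X'$ and $\kappa$ generate $\OO'$.
\end{proof}

\subsection{Vanishing of $\fc$}

\begin{proposition}\label{zero}
The divisor $\fc$ is zero.
\end{proposition}

\begin{proof}
Suppose first that $\fc$ contains a point $p\ne\sigma p$. By Lemma~\ref{inj} and (V1), $\OO'$ contains the whole local factors of $\OO_\fc$ at $p$ and at $\sigma p$. Generically $S$ contains the generator $\psi$. By Lemma~\ref{mod} it therefore contains the summands of $H$ at $p$ and at $\sigma p$. These summands are dual to each other, while $S$ is isotropic. This is a contradiction.

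So $\fc=\sum m_jp_j$ with fixed points $p_j$ and $m_j>0$; assume that $\fc\ne0$. The anti-invariant differential $\Omega$ has a pole of order $m_j$ at $p_j$, so $m_j$ is even and $m_j\ge2$. Let $m=m_1$ be the largest of these numbers. We obtain a contradiction in three steps.

{\it Step 1.} Let $H_1$ be the kernel of the evaluation map $H\to\bar H=\bigoplus_j\alpha(p_j)$, and put $H_2=H_1^\perp\cong\bar H^*$. Since all $m_j\ge2$, we have $H_2\subset H_1$, and $H_1/H_2$ is homogeneous. Let $\bar S\subset\bar H$ be the saturation of the image of $S$, and put $\bar\ell=-c_1(\bar S)\ge0$.

As $S$ is Lagrangian, $S\cap H_2$ is the annihilator of $\bar S$, so $-c_1(S\cap H_2)=\bar\ell$. The quotient $S/(S\cap H_1)$ is a subsheaf of full rank in $\bar S$, so it has $-c_1\ge\bar\ell$. The remaining piece $(S\cap H_1)/(S\cap H_2)$ has $-c_1\ge0$ by (\ref{nef}). Therefore
\[
0\le2\bar\ell\le\ell_S\le\ell .
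\]
The self-adjoint endomorphism $\mu\phi_{\bar\ell}$ of $X$ thus has its eigenvalues in $[0,1]$, so it is an idempotent. Hence $\phi_{\bar\ell}\,\mu\,\phi_{\bar\ell}=\phi_{\bar\ell}$. Moreover $\phi_{\bar\ell}$ vanishes on $X'=\mu\hat\imath(J)$. So $\phi_{\bar\ell}\,\mu$ is the identity on $\im\phi_{\bar\ell}$ and zero on $\im\hat\imath$, and
\begin{equation}\label{cap}
\im\phi_{\bar\ell}\cap\im\hat\imath=0 .
\end{equation}

{\it Step 2.} The Pl\"ucker coordinate of $\bar S$ with index set $I$ is a section of the line bundle $(\det\bar S)^{-1}\otimes\bigotimes_{j\in I}\alpha(p_j)$, whose class is $\bar\ell$. If two bundles of class $\bar\ell$ have nonzero sections, both are trivial on a general coset of the identity component of $\ker\phi_{\bar\ell}$. Their ratio then lies in $\im\phi_{\bar\ell}$.

Since $\psi$ has a nonzero component at $p_1$, there is a set $I\ni1$ with nonzero Pl\"ucker coordinate. The generic fibre of $\bar S$ contains a vector $\bar s$ whose component is nonzero at $p_1$ and zero at the other $p_j$ with $j\in I$. If its component at $p_j$ is nonzero for some $j\notin I$, then the coordinate with index set $(I\cup\{j\})\setminus\{1\}$ is nonzero. In this case $\alpha(p_j)-\alpha(p_1)$ lies in both groups of (\ref{cap}), so it vanishes. Thus {\it $\bar s$ is supported on the fibre of $\alpha$ through $p_1$}. Lift it to an element $s$ of the generic fibre of $S$.

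{\it Step 3.} By Lemma~\ref{count} and (V2), there is $\omega\in\mathcal V$ which is nonzero at $p_1$ and zero at the other $p_j$ in this fibre. By Lemma~\ref{mod}, $v_\omega^{m-1}s$ lies in the generic fibre of $S$. At a point $p_j$ outside the fibre it vanishes to order at least $m$, since $s$ vanishes there. At a point $p_j\ne p_1$ of the fibre it vanishes to order at least $2(m-1)\ge m$. So its components in $H$ at all $p_j\neq p_1$ are zero. At $p_1$ it vanishes to order exactly $m-1$. Its pairing with $\psi$ is therefore the residue of a simple pole, and this is not zero. This contradicts the isotropy of $S$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
Assume (iii). By Propositions~\ref{zero} and~\ref{cl}, the map $Z\mapsto\NN_Z(-\infty)$ sends $X$ to $P^c$ and pulls $\Theta$ back to $D$. It is a translate of $i$, so it is surjective by Proposition~\ref{inv}. Translations by $\ker i$ preserve $D$, so it is injective by (N2). Hence $i$ is an isomorphism of polarized abelian varieties from $X$ to $P$. The curve $C$ is smooth, $\sigma$ fixes $\infty$, and $i(U)$ is tangent to the Abel image of $C$ at $\infty$. This proves (i) and the last assertion. The implications from (i) to (ii) and from (ii) to (iii) were proved in Section~\ref{S2}.
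\end{proof}

\appendix

\section{Examples}

(I) In Hirota's notation, and under (N1), equation (\ref{div}) says that
\[
\big(D_U^4-4D_UD_V\big)\theta\cdot\theta=\theta\,\eta\qquad\mbox{for some }\eta\in H^0(X,\mathcal L).
\]
This is an identity in $H^0(X,\mathcal L^2)$. It is thus a finite system of polynomial equations for $U$, $V$ and the coordinates of $\theta$ and $\eta$.

(II) If $\mathcal L$ is principal, then $\eta$ is a multiple of $\theta$, and (I) is the bilinear KdV equation. Here $h=0$, and Theorem~\ref{main} reduces to the known characterization of hyperelliptic Jacobians.

(III) Let $X$ be an elliptic curve, $U=1$ and $D=x_1+x_2$ with $x_1\ne x_2$. Then $u=-\wp(x-x_1)-\wp(x-x_2)+c$, and $u_0$ has the same value at both points. So (\ref{pole}) always holds for a suitable $V$. Condition (N2) says that $x_1-x_2$ is not a half-period. Every such divisor is therefore $\Theta\cap P^c$ for a double covering of an elliptic curve by a curve of genus $2$.

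\end{document}
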